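\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\ups}{\upsilon}
\newcommand{\F}{{\mathcal F}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\op}{\mathrm{op}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp restriction bounds for Neumann eigenfunctions]{Sharp $L^p$ restriction bounds for Neumann eigenfunctions of compact manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a smooth compact manifold with boundary, of dimension $n\ge3$. Let $\phi_\lambda$ be an $L^2$-normalized Neumann eigenfunction or spectral cluster of frequency $\lambda$, with Dirichlet data $u_\lambda=\phi_\lambda|_{\p M}$. Our first main result (Theorem \ref{T1}) is the bound
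$$\|u_\lambda\|_{L^p(\p M)}=O\big(\lambda^{(n-1)(1/2-1/p)}\big),\qquad p\ge \frac{6n}{3n-4},$$
including the endpoint and with no assumption on the curvature of $\p M$. Interpolated with Tataru's $O(\lambda^{1/3})$ bound in $L^2$, it gives the optimal cluster estimate for every $p\in[2,\infty]$ on every smooth bounded Euclidean domain. In Theorem \ref{T2} we show that the interior exponents of Burq--G\'erard--Tzvetkov, such as $\lambda^{1/4+\epsilon}$ in $L^2$, hold on an open part of the boundary exactly when its second fundamental form is nonpositive.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Restriction bounds along the boundary}
Let $(M,g)$ be a compact $C^\infty$ Riemannian manifold of dimension $n\geq3$ with $C^\infty$ boundary. Let $\Pi_\lambda$ be the projection onto the Neumann eigenfunctions with eigenvalue in $[\lambda^2,(\lambda+1)^2]$. For $2\le p\le\infty$ we write
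$$s=\frac12-\frac1p .$$

On a closed manifold the size of eigenfunctions along a hypersurface $\Sigma$ is well understood. Burq, G\'erard and Tzvetkov \cite{BGT} and Hu \cite{Hu} proved that
\begin{equation}\label{bgt}
\|\Pi_\lambda\|_{L^2\to L^p(\Sigma)}=O(\lambda^{\sigma_0(p)}),\qquad \sigma_0(p)=\max\Big(\frac14+\frac{n-2}2s,\ (n-1)s\Big).
\end{equation}
The case $\Sigma=\p M$ is harder, because of the rays that creep along the boundary. To our knowledge the sharp general bound was known only at the two ends of the range. For $p=2$ it is Tataru's estimate $O(\lambda^{1/3})$ \cite{Ta}; see also \cite{BHT}. For $p=\infty$ it is
\begin{equation}\label{sup}
\|\Pi_\lambda\|_{L^2\to L^\infty(M)}=O(\lambda^{(n-1)/2}),
\end{equation}
for which see \cite{Gr,So,Sm}, and \cite{CT2} for a stationary proof in the case of eigenfunctions. The closest earlier work on intermediate $p$ is by Blair \cite{Bl}, who regards the double of $M$ as a manifold with a Lipschitz metric. He obtains the exponent $\frac43\sigma_0(p)$ for $p\le\frac{2n}{n-1}$, and $\sigma_0(p)+\frac1{3p}$ for a range of larger $p$.

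Our first result determines the optimal exponent for all $p$. We denote by $\II$ the second fundamental form of $\p M$, with the sign that makes it positive for a Euclidean ball.

\begin{theorem}\label{T1}
For $2\le p\le\infty$ and $\lambda\ge1$,
$$\|\Pi_\lambda f\|_{L^p(\p M)}\le C\lambda^{\sigma_1(p)}\|f\|_{L^2(M)},\qquad
\sigma_1(p)=\begin{cases}\frac13+\frac{n-2}2s,&2\le p\le p_c,\\[2pt] (n-1)s,&p_c\le p\le\infty,\end{cases}$$
where $p_c=\frac{6n}{3n-4}$. If $\Gamma\subset\p M$ is open and $\II$ has a positive eigenvalue at some point of $\Gamma$, then for every $p$
$$\limsup_{\lambda\to\infty}\lambda^{-\sigma_1(p)}\|\Pi_\lambda\|_{L^2\to L^p(\Gamma)}>0 .$$
\end{theorem}

\begin{remark}
Every smooth bounded domain in $\R^n$ has a boundary point where $\II>0$, so the theorem is sharp on all such domains. For $p\geq p_c$ the boundary obeys the same bound as an interior hypersurface. When $n=3$ the critical estimate is $\|u_\lambda\|_{L^{18/5}}=O(\lambda^{4/9})$, whereas \cite{Bl} gives the exponent $29/54$.
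\end{remark}

\begin{remark}
By H\"older's inequality, Theorem \ref{T1} gives a non-concentration estimate on arbitrary measurable sets $E\subset\p M$:
$$\int_E|u_\lambda|^2\le C\big(\lambda^{n-1}|E|\big)^{\frac4{3n}} .$$
For clusters this is saturated by balls of radius $\lambda^{-1}$, and also by tubes of radius $\lambda^{-1/2}$ around boundary geodesics on which $\II>0$.
\end{remark}

\subsection{Restriction bounds along flat and concave boundary components}
Christianson and Toth \cite{CT} asked how far the interior bounds extend to the boundary. They obtained $O(\lambda^{1/4+\epsilon})$ in $L^2$ on the flat edges of a class of convex planar domains, and proposed the Riemannian setting as a further problem. For smooth boundaries our second result gives the answer.

\begin{theorem}\label{T2}
Let $\Gamma\subset\p M$ be compact, and suppose that $\II\le0$ in a neighbourhood of $\Gamma$. Then for every $\epsilon>0$
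$$\|\Pi_\lambda f\|_{L^p(\Gamma)}\le C_\epsilon\lambda^{\sigma_0(p)+\epsilon}\|f\|_{L^2(M)},\qquad 2\le p\le\infty .$$
For $p>\frac{2n}{n-1}$ one may take $\epsilon=0$.
\end{theorem}

By the second part of Theorem \ref{T1}, the conclusion fails for each $p<p_c$ near any point where $\II$ has a positive eigenvalue. The form $\II$ in Theorem \ref{T2} may degenerate in any way. For totally geodesic boundaries the double of $M$ has a $C^2$ metric, and the estimate follows from \cite{Bl}.

\begin{remark}
The proofs are local. They therefore apply on compact subsets of the smooth part of the boundary of a domain with corners. We make no claim at the corners themselves, and we do not remove the $\epsilon$ in Theorem \ref{T2} when $p\le\frac{2n}{n-1}$.
\end{remark}

Let us describe the proof. A wave meeting a convex boundary at a small angle $\theta$ is reflected about $1/\theta$ times in unit time. Estimating each reflection separately loses a power of $\theta$. The loss is real only if the wave can refocus in the tangential directions many times, and we must rule this out.

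In Section \ref{S2} we reduce to strictly convex boundaries by an induction on scales. After a parabolic rescaling around a boundary geodesic, the curvature along the geodesic is close to a polynomial in time. Decoupling splits the wave into narrower beams, and only a bounded number of time intervals meet the zeros of that polynomial. In Section \ref{S3} we treat the strictly convex case. At small angles we expand the Dirichlet data in whispering gallery modes. At larger angles we use a Rellich identity, built from approximate first integrals of the billiard, to show that distant peaks of $u_\lambda$ are fed by essentially disjoint families of rays. The commutator estimates are proved in Section \ref{S4}.

Several ingredients are borrowed. The decomposition by angle and the parabolic rescaling come from the work of Smith and Sogge on interior $L^p$ norms \cite{SS}. We use the decoupling theorem of Bourgain and Demeter \cite{BD}. The phases in Section \ref{S3} are a finite-order version of those of Melrose and Taylor \cite{MT}; for their use with gallery modes see \cite{ILLP}. The splitting by height and the counting of peaks are in the spirit of \cite{Bo} and \cite{KST}. Commutants of the form used in Lemma \ref{flux} are classical in the propagation of singularities \cite[\S24.4]{Ho}, and the use of Rellich multipliers at small scales follows \cite{CT}.

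Throughout, $h=\lambda^{-1}$, $d=n-2$, and $\|\cdot\|$ is the $L^2$ norm. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The symbol $o(1)$ refers to $h\to0$ with all other parameters fixed. We use the semiclassical calculus of \cite{Zw}, and usually omit errors that are $O(h^\infty)$.

\section{Reduction to strictly convex glancing points}\label{S2}

\subsection{Quasimodes}
We work in the half-space $x\ge0$, with tangential variables $z=(t,y)\in\R\times\R^d$ and dual variables $\xi$ and $\zeta=(\tau,\eta)$. Consider operators
$$P=(hD_x)^2+R,\qquad R=r^w(x,z,hD_z).$$
Here $r$ is a real polynomial of degree at most two in $\zeta$ with smooth coefficients, and $\p_\zeta r\ne0$ where $r=0$. Put
$$H=\xi^2+r,\qquad \Z=\{H=0,\ x\ge0\},\qquad r_0=r|_{x=0}.$$
The zeros of $r_0$ are the \emph{glancing points}. A \emph{quasimode} is a function $\phi\in H^2$, supported in a fixed ball, such that
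$$\p_x\phi|_{x=0}=0,\qquad \|\phi\|_P:=\|\phi\|_{H^2_h}+h^{-1}\|P\phi\|\le1 .$$
We always write $u=\phi|_{x=0}$.

A \emph{cutoff} is a properly supported operator $A=a^w(x,z,hD_z)$ with $a\in C_c^\infty$ independent of $x$ near $x=0$. Cutoffs preserve the Neumann condition. If $\tilde A$ is a cutoff whose symbol is $1$ near $\operatorname{supp}a$, then
\begin{equation}\label{local}
\|A\phi\|_P\lesssim\|\tilde A\phi\|+h^{-1}\|\tilde AP\phi\|+o(1).
\end{equation}
To see this, commute $A$ with $P$ and bound the localization of $hD_x\phi$ by an integration by parts.

Our goal is the estimate
\begin{equation}\label{goal}
\|b^w(z,hD_z)u\|_{L^p}\le Ch^{-\sigma}\quad\text{for all quasimodes }\phi .
\end{equation}
We say that it \emph{holds near} $m_0\in T^*\R^{n-1}$ if it holds for all $b\in C_c^\infty$ supported in some neighbourhood of $m_0$. Bernstein's inequality gives
\begin{equation}\label{bern}
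\|b^wv\|_{L^p}\lesssim h^{-(n-1)s}\|v\| .
\end{equation}

The next two lemmas are proved in Section \ref{S4}. Their constants are uniform when $r$ ranges over a bounded set in $C^\infty$ on which the stated lower bounds are uniform.

\begin{lemma}\label{basic}
Let $\phi$ be a quasimode and $A$ a cutoff.
\begin{enumerate}
\item[(a)] $\|u\|\lesssim h^{-1/3}$.
\item[(b)] If $b\in C_c^\infty(\{r_0\ne0\})$, then $\|b^wu\|\lesssim1$.
\item[(c)] If $\p_\tau r\ge c>0$ near $\operatorname{supp}a$, then $\|\mathbf 1_J(t)A\phi\|^2\le C|J|+o(1)$ for every interval $J$, with $C$ independent of $J$.
\item[(d)] Suppose $\p_xr\le-c<0$ near $\operatorname{supp}a$. Let $\chi\in C_c^\infty(\R)$ and $0<\epsilon<\frac12$. Then $\|\chi(r/\delta^2)^wA\phi\|^2\le C\delta^{1-2\epsilon}+o(1)$ for $0<\delta<1$, with $C$ independent of $\delta$.
\end{enumerate}
\end{lemma}

Fix a small $\varepsilon>0$, depending only on $n$. Let $S_\varepsilon$ be the class of symbols supported in a fixed compact set with $|\p^\alpha q|\le C_\alpha h^{-\varepsilon(1+|\alpha|)}$. In this class, compositions and the sharp G\aa rding inequality have errors $O(h^{1-C\varepsilon})$. By Lemma \ref{basic}(a), such errors are $O(1)$ in quadratic forms evaluated on $u$.

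\begin{lemma}\label{flux}
Let $q=q_0+q_1\xi$, with $q_j(x,z,\zeta)\in S_\varepsilon$ real. If $|q|+|\{H,q\}|\le1$ on $\Z$, then every quasimode satisfies
$$\big|\big\langle (q_1r)^w|_{x=0}\,u,u\big\rangle\big|\lesssim1 .$$
\end{lemma}

The strictly convex case is the subject of Section \ref{S3}, where we prove the following.

\begin{proposition}\label{gliding}
Let $p=p_c$ and $\sigma=(n-1)s$. Suppose that at a glancing point $m_0$ we have
$$\p_\tau r\ge c,\qquad \p_xr\ge c,\qquad \p_\zeta^2r\ge c\ \text{ on }\ker\p_\zeta r ,$$
for some $c>0$. Then \eqref{goal} holds near $m_0$. The neighbourhood and the constant depend on $r$ only through $c$ and bounds for the derivatives of $r$.
\end{proposition}

\subsection{Induction on scales}
In boundary normal coordinates, $-h^2\Delta-1$ equals $P$ with
\begin{equation}\label{lap}
r=\sum g^{jk}(x,z)\zeta_j\zeta_k-1,
\end{equation}
up to an operator of norm $O(h)$ from $H^1_h$ to $L^2$. At glancing points, $\p_xr=2\,\II(\zeta^\sharp,\zeta^\sharp)$.

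\begin{proposition}\label{reduction}
Let $r$ be given by \eqref{lap} and let $m_0$ be a glancing point. Suppose that
$$2\le p\le\frac{2n}{n-2},\qquad \sigma\ge(n-1)s,\qquad \gamma:=2\sigma-ds-\frac12>0 .$$
Assume either that $(p,\sigma)$ is as in Proposition \ref{gliding}, or that $\p_xr\le0$ at all glancing points near $m_0$. Then \eqref{goal} holds near $m_0$.
\end{proposition}

\begin{proof}
Choose coordinates with $\p_\tau r>0$ at $m_0$, and fix an integer $N\ge\max(2,2/\gamma)$.

\smallskip
\noindent{\bf Step 1: frames.} Let $m$ be a glancing point near $m_0$, and let $t\mapsto(y_0,\tau_0,\eta_0)$ be the bicharacteristic of $r_0$ through $m$. Take $y-y_0(t)$ as the new variable $y$, and conjugate $P$ by $\exp\frac ih\big(\int(\tau_0+\eta_0\cdot\dot y_0)\,dt+\eta_0\cdot y\big)$. The symbol becomes
$$r(x,t,\,y_0+y,\ \tau_0+\tau-\dot y_0\cdot\eta+\dot\eta_0\cdot y,\ \eta_0+\eta).$$
By Hamilton's equations this is
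$$c(t)\tau+G(t)\eta\cdot\eta+\kappa(t)x+O\big(|\eta|^3+|y|(|y|+|\eta|)+(|x|+|\tau|)(|x|+|\tau|+|y|+|\eta|)\big),$$
with $c>0$ and $G>0$. Change $t$ affinely and $y$ linearly, so that $m$ lies over $t=0$, $c(0)=1$ and $G(0)=\mathrm{Id}$. For small $L,\alpha$ with $L^N\le\alpha$, substitute
$$t=Lt',\qquad (x,y)=\alpha L(x',y'),\qquad h=\alpha^2Lh',$$
and divide by $\alpha^2$. Dropping primes, the new symbol is
\begin{equation}\label{frame}
\tau+|\eta|^2+x\,k(t)+e,\qquad e=O(L+\alpha)\ \text{ in }C^\infty\text{ on compact sets}.
\end{equation}
Here $k$ is the Taylor polynomial of degree $N-1$ of $(L/\alpha)\kappa(Lt)$. We call this the $(L,\alpha)$-\emph{frame} centred at $m$.

The transformation preserves the Neumann condition, and it respects Weyl quantization up to $O(h^2)$. The same construction can be applied to the symbol \eqref{frame}, with parameters $(L',\alpha')$. The resulting \emph{subframe} is an $(LL',\alpha\alpha')$-frame of the original symbol, so \eqref{frame} holds for it with the same constants.

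Let $|k|$ be the largest modulus of a coefficient of $k$. Fix a small $c_1>0$, and let $L_0$ be a much smaller constant chosen below. A frame is \emph{admissible} if
$$L^N\le\alpha,\qquad L+\alpha\le L_0,\qquad |k|\le1,\qquad |m-m_0|\le c_1-(L+\alpha)^{1/2}.$$
Consider a subframe of an admissible frame, centred in the ball $|(z,\zeta)|\le3$, with $L'^N\le\alpha'$ and $L',\alpha'\le\frac14$. It satisfies the first, second and fourth conditions. Its polynomial $k'$ satisfies
\begin{equation}\label{child}
|k'|\le C(L'/\alpha')(|k|+L_0).
\end{equation}

Fix a cutoff $B_0$ on the boundary whose symbol is $1$ on $|(z,\zeta)|\le1$ and is supported in $|(z,\zeta)|\le2$. For $h_*>0$ let $\C=\C(h_*)$ be the best constant in
$$\|B_0u\|_{L^p}\le\C h^{-\sigma},$$
taken over all admissible frames, all $h\in[h_*,1]$ and all quasimodes. It is finite by \eqref{bern}. There is an admissible frame centred at $m_0$: take $L$ small and $\alpha=CL$. So it suffices to bound $\C$ independently of $h_*$.

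\smallskip
\noindent{\bf Step 2: one subdivision.} Work in an admissible frame, and fix $(L',\alpha')$ so that all subframes just described are admissible. Let $c_0$ be a small absolute constant. Let $\psi_J(t)$ be a bump function adapted to an interval $J$ of length $c_0L'$, and let $\chi\in C_c^\infty((-c_0,c_0))$ be $1$ near $0$. Put
$$u_J=\chi\big((hD_t+|hD_y|^2)/\alpha'^2\big)\psi_JB_0u .$$
If $L_0$ is small in terms of $(L',\alpha')$, then $\psi_JB_0u-u_J$ is microlocalized where $|r_0|\gtrsim\alpha'^2$. By Lemma \ref{basic}(b) and \eqref{bern},
\begin{equation}\label{rest}
\|\psi_JB_0u-u_J\|_{L^p}\le C(L',\alpha')h^{-\sigma}.
\end{equation}
We claim that
\begin{equation}\label{step}
\|u_J\|_{L^p}\le C\,\C h^{-\sigma}\alpha'^{\gamma/2}\,\mathfrak m_J^{1/2},\qquad
\mathfrak m_J=\frac{\|A_J\phi\|^2}{L'}+\frac{L'}{h^2}\|\mathbf 1_{CJ}(t)P\phi\|^2+o(1),
\end{equation}
with $C$ independent of $(L',\alpha')$. Here $A_J$ is a cutoff to
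$$t\in CJ,\qquad x\lesssim\alpha'L',\qquad |\tau+|\eta|^2|\lesssim\alpha'^2,\qquad |(z,\zeta)|\le3 .$$

We use the theorem of Bourgain and Demeter \cite{BD} in the following form. Let $2\le p\le 2(d+2)/d$, and let the Fourier transform of $v$ be supported in an $\alpha'^2$-neighbourhood of a bounded part of the paraboloid in $\R^{1+d}$. Then
$$\|v\|_{L^p}\le C_\epsilon\alpha'^{-\epsilon}\Big(\sum_c\|v_c\|_{L^p}^2\Big)^{1/2},$$
where the $v_c$ come from a smooth partition of $\eta$-space into cubes of side $c_0\alpha'$.

Apply this to $u_J$ with $\epsilon=\gamma/2$. If the cube $c$ has centre $\eta_c$, split the corresponding piece further by a partition of unity in $y-2t\eta_c$ at scale $c_0\alpha'L'$. This partition has bounded overlap. Hence
$$\|u_J\|_{L^p}\lesssim\alpha'^{-\gamma/2}\Big(\sum_j\|(D_j\phi)|_{x=0}\|_{L^p}^2\Big)^{1/2},$$
where $D_j$ is the product of the cutoffs just described with $\chi(x/\alpha'L')$.

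To each $j$ attach the subframe centred at a glancing point in the middle of the support of $D_j$. Suppose first that $e=0$. Then the coordinates of this subframe satisfy
$$t=t_j+L't',\quad y=y_j+2\eta_c(t-t_j)+\alpha'L'y',\quad \eta=\eta_c+\alpha'\eta',\quad \tau+|\eta|^2=\alpha'^2(\tau'+|\eta'|^2).$$
In these coordinates the principal symbol of $D_j$ is supported in the ball of radius $\frac12$, and its derivatives are bounded independently of $(L',\alpha')$. The same is true for general $e$, once $L_0$ is small.

For small $h$ we have $h'\in[h_*,1]$. So we may apply the definition of $\C$ and \eqref{local} in the subframe. The boundary volume scales by $L'^{d+1}\alpha'^d$, and the interior volume by a further factor $\alpha'L'$. Scaling back gives
$$\|(D_j\phi)|_{x=0}\|_{L^p}\lesssim\C h^{-\sigma}\alpha'^\gamma L'^{\sigma-(n-1)s}\Big(L'^{-1/2}\|\tilde D_j\phi\|+L'^{1/2}h^{-1}\|\tilde D_jP\phi\|+o(1)\Big),$$
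with slightly larger cutoffs $\tilde D_j$. Their symbols have bounded overlap, and $L'^{\sigma-(n-1)s}\le1$. Summing the squares with G\aa rding's inequality proves \eqref{step}.

\smallskip
\noindent{\bf Step 3: closing the induction.} Lemma \ref{basic}(c) gives $\mathfrak m_J\lesssim1$. Let $\delta>0$ be small. There are two cases.

\emph{Case 1: $|k|\le\delta^N$.} Take $(L',\alpha')=(\delta,\delta^N)$. By \eqref{child} the subframes are admissible if $\delta$, and then $L_0$, are small. Use a partition of unity with $O(1/\delta)$ intervals $J$. The $u_J$ have boundedly overlapping supports up to negligible errors, so
$$\Big\|\sum_Ju_J\Big\|_{L^p}\lesssim\C h^{-\sigma}\delta^{N\gamma/2-1/p}\le\C h^{-\sigma}\delta^{1/2}.$$

\emph{Case 2: $|k|>\delta^N$.} We now use subframes with $\alpha'=C_1L'$, where $C_1$ is so large that \eqref{child} gives $|k'|\le1$. Partition $|t|\le2$ into intervals of length $c_0\delta$.

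Only $O_N(1)$ of these intervals lie within $C\delta$ of a complex root of $k$. For them take $L'=\delta$. By \eqref{step}, their $u_J$ contribute $O(\C h^{-\sigma}\delta^{\gamma/2})$.

Near each remaining interval, factoring $k$ shows that $|k(t)|\gtrsim\delta^{2N}$. For small $L_0$, the function $\p_xr=k+\p_xe$ then has a fixed sign there, and $|\p_xr|\gtrsim\delta^{2N}$.

Suppose the sign is positive. This cannot occur under the second alternative in the proposition, because $\p_xr\le0$ on the central bicharacteristic of the frame. Under the first alternative, Proposition \ref{gliding} and Lemma \ref{basic}(b) bound the contribution by $C_\delta h^{-\sigma}$.

If the sign is negative, subdivide again with $L'=\delta_1\ll\delta$. On the supports of the new $A_J$ we have $|r|\lesssim\delta_1^2$. Lemma \ref{basic}(d), with $\epsilon=\min(\gamma,1)/4$, therefore gives $\sum_J\mathfrak m_J\le C_\delta\delta_1^{-\gamma/2}$. Since $p\ge2$, these $u_J$ contribute at most $C_\delta\,\C h^{-\sigma}\delta_1^{\gamma/4}$.

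Now choose $\delta$, then $\delta_1$, then $L_0$, and finally an upper bound $h_0$ for $h$. Together with \eqref{rest}, both cases give
$$\|B_0u\|_{L^p}\le(C'+\tfrac12\C)h^{-\sigma},\qquad h_*\le h\le h_0,$$
with $C'$ independent of $h_*$ and of the frame. For $h\ge h_0$ the same bound is trivial after enlarging $C'$. Hence $\C\le2C'$.
\end{proof}

\subsection{Proof of the upper bounds in Theorems \ref{T1} and \ref{T2}}
Let $\|f\|=1$. Localize $\Pi_\lambda f$ to a boundary chart by a function independent of $x$ near $x=0$. The result $\phi$ is a bounded multiple of a quasimode for \eqref{lap}.

Let $\chi(\zeta)$ be $1$ on a large ball, and put $w=(1-\chi(hD_z))\phi$. Then $\|Pw\|\lesssim h$ and $\langle Pw,w\rangle\gtrsim\|w\|_{H^1_h}^2$. Elliptic regularity gives $\|w\|_{H_h^2}\lesssim h$. By the trace and Sobolev inequalities, the trace of $w$ is $O(h^{1/2-(n-1)s})$ in $L^p$ for $p\le\frac{2n}{n-2}$.

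It remains to prove \eqref{goal} near each point of a compact set. At non-glancing points use Lemma \ref{basic}(b) and \eqref{bern}. At glancing points use Proposition \ref{reduction}, as follows.

For Theorem \ref{T1}, take $p=p_c$. Then $s=\frac2{3n}$ and $\gamma=ns-\frac12=\frac16$. The other exponents follow by interpolation with Lemma \ref{basic}(a) and \eqref{sup}.

For Theorem \ref{T2}, take $\sigma=\sigma_0(p)+\epsilon$ when $p\le\frac{2n}{n-1}$, so that $\gamma=2\epsilon$. Take $\sigma=(n-1)s$ when $\frac{2n}{n-1}<p\le\frac{2n}{n-2}$, so that $\gamma=ns-\frac12>0$. Interpolation with \eqref{sup} covers larger $p$.\qed

\section{Estimates near gliding directions: Proof of Proposition \ref{gliding}}\label{S3}

In this section $p=p_c$, so that $ns=\frac23$ and $\sigma=(n-1)s$. The idea is to compare $P$ with the model operator
$$P_0=(hD_X)^2+X-I .$$
The parameter $I$ is roughly the square of the angle of incidence. We construct the comparison only to finite order in $I$. For $|I|$ below a small power of $h$, this is accurate enough to see the discrete spectrum of the model. For larger $I$ we use only the classical first integrals that it provides.

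\subsection{The phase functions}
Write $m_0=(t_0,y_0,\tau_0,\eta_0)$ and $\ups=(I,\nu)\in\R\times\R^d$.

\begin{lemma}\label{phases}
For every integer $K\geq2$ there are smooth real functions $\vartheta$ and $X$ of $(x,z,\ups)$, defined near $(0,t_0,y_0,0,\eta_0)$, with the following properties. At $x=0$,
$$X=0,\qquad \p_xX>0,\qquad \p_x\vartheta=0,\qquad \det\p_z\p_\ups\vartheta\ne0 .$$
At the base point, $\p_z\vartheta=(\tau_0,\eta_0)$. For a smooth function $E>0$ and all $\Xi\in\R$,
\begin{equation}\label{eik}
H(x,z,d\vartheta+\Xi\,dX)=E\cdot(\Xi^2+X-I)+e_0+e_1\Xi,\qquad e_j=O\big((|x|+|I|)^K\big),
\end{equation}
where $d$ is the differential in $(x,z)$.
\end{lemma}

\begin{proof}
The coefficient of $\Xi^2$ on the left defines $E$. It equals $X_x^2$ plus the quadratic part of $r$ evaluated at $X_z$. The other two coefficients give the equations
\begin{equation}\label{two}
\vartheta_x^2+r(x,z,\vartheta_z)=E(X-I),\qquad 2\vartheta_xX_x+\p_\zeta r(x,z,\vartheta_z)\cdot X_z=0 .
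\end{equation}
We seek $\vartheta=\sum_{j=0}^K\vartheta_j$ and $X=\sum_{j=1}^KX_j$, where $\vartheta_j$ and $X_j$ are homogeneous polynomials of degree $j$ in $(x,I)$, with coefficients depending on $(z,\nu)$.

Let $\vartheta_0$ solve $r_0(z,\p_z\vartheta_0)=0$, with $\vartheta_0=y\cdot\nu$ at $t=t_0$. Evaluating at $(0,z,\p_z\vartheta_0)$, put $V=\p_\zeta r\cdot\p_z$ and $\kappa=\p_xr>0$. The vector field $V$ is transversal to $t=t_0$. Set
$$X_1=\kappa^{1/3}x,\qquad \vartheta_1=c_1I,\qquad Vc_1=-\kappa^{2/3}.$$
This solves the first equation through degree one, and the second in degree zero.

Let $j\ge2$, and suppose that the terms of lower degree are known. In degree $j-1$, the second equation expresses $2\kappa^{1/3}\p_x\vartheta_j$ through known terms. This determines $\vartheta_j$ up to a term $c_jI^j$. In degree $j$, the first equation reads
$$\mathcal LX_j=I^jVc_j+\text{known terms},\qquad \mathcal L=\kappa^{2/3}+2\kappa^{1/3}(X_1-I)\p_x .$$
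On the basis $(X_1-I)^iI^{j-i}$, the operator $\mathcal L$ is diagonal with eigenvalues $(2i+1)\kappa^{2/3}$. Hence $X_j=\kappa^{-2/3}I^jVc_j+\text{known terms}$. Choose $c_j$ by solving an ordinary differential equation along $V$, so that $X_j=0$ at $x=0$.

This proves \eqref{eik}. At $x=0$ we have $X_z=0$, so the second equation in \eqref{two} forces the polynomial $\vartheta_x|_{x=0}$ in $I$ to vanish. Finally, $V\p_\nu\vartheta_0=0$, $Vc_1\ne0$, and $\p_y\p_\nu\vartheta_0=\mathrm{Id}$ at $t=t_0$. These give the nondegeneracy.
\end{proof}

The order $K$ will depend only on $n$. When no $x$ is written, $\vartheta$ is evaluated at $x=0$. The relations
$$\zeta=\p_z\vartheta,\qquad (S,Y)=\p_\ups\vartheta$$
define canonical coordinates $(S,Y,I,\nu)$ near $m_0$. In them, $-r_0$ is a smooth positive multiple of $I$.

At $I=0$, the map $\nu\mapsto\p_z\vartheta$ parametrizes the hypersurface $\{r_0=0\}$, whose second fundamental form is definite. Shrinking all neighbourhoods, we obtain the following alternative for $z\ne z'$ and each fixed $I$. On the whole $\nu$-ball, the function
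\begin{equation}\label{Theta}
\Theta(\nu)=\frac{\vartheta(z,I,\nu)-\vartheta(z',I,\nu)}{|z-z'|}
\end{equation}
either satisfies $|\nabla\Theta|\gtrsim1$ or has a uniformly definite Hessian. Indeed, $\Theta$ is $C^2$-close to a height function of that hypersurface.

For a smooth compactly supported amplitude $b(z,\ups)$, put
$$\F_bF(z)=h^{-\frac{n-1}2}\int e^{i\vartheta(z,\ups)/h}b(z,\ups)F(\ups)\,d\ups .$$
This operator is bounded on $L^2$, and it maps $L^2$ to $L^p$ with norm $O(h^{-\sigma})$. Fix a real $a$ that is $1$ near the base point. Then choose $b$, with an asymptotic expansion in $h$, so that $\F_b\F_a^*=\mathrm{Id}$ microlocally near $m_0$.

\subsection{An oscillatory integral bound}
Let $\mu$ be a finite positive measure supported near $I=0$. Let $|\mu|$ be its total mass, and let $\mu^*(l)$ be the largest mass of an interval of length $l$. Put
$$T_\mu f(z)=h^{-d/2}\iint e^{i\vartheta(z,I,\nu)/h}\,b\,f(I,\nu)\,d\nu\,d\mu(I).$$

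\begin{lemma}\label{TT}
With a sum over dyadic $T\in[h,1]$,
$$\|T_\mu\|^2_{L^2(d\mu\,d\nu)\to L^p}\lesssim\sum_T\big(T\mu^*(h/T)\big)^{1-2s}\big(|\mu|\,(hT)^{-d/2}\big)^{2s}.$$
\end{lemma}

\begin{proof}
Decompose the kernel of $T_\mu T_\mu^*$ into blocks $Q\times Q'$. Here $Q,Q'$ are cubes of side $T$ at distance $\approx T$, or neighbouring cubes of side $\approx h$. By \eqref{Theta} and stationary phase in $\nu$, the kernel is $O(|\mu|(hT)^{-d/2})$ on such a block.

Let $\chi_Q$ be a bump function adapted to $Q$. Integration by parts in $z$ bounds the kernel of $T_\mu^*\chi_Q^2T_\mu$ by
$$C_jh^{-d}T^{d+1}\big(1+T|\ups-\ups'|/h\big)^{-j}\quad\text{for every }j.$$
By Schur's test, each block of $T_\mu T_\mu^*$ therefore has $L^2$ norm $O(T\mu^*(h/T))$. Interpolate between the two bounds. Each $Q$ is paired with boundedly many $Q'$, so the blocks of one size can be summed without loss.
\end{proof}

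We use two consequences. First take $d\mu=h^{-1}\mathbf 1_{|I|\le\theta^2}\,dI$, with $\theta^2\geq h$. Then $|\mu|\approx\theta^2/h$ and $T\mu^*(h/T)\lesssim\min(1,T\theta^2/h)$. Since $ns<1$ and $d\ge1$, the terms decay geometrically away from $T=h/\theta^2$. Thus
\begin{equation}\label{shell}
\|\F_b(\mathbf 1_{|I|\le\theta^2}F)\|_{L^p}\lesssim h^{-\sigma}\theta^{2/3}\|F\| .
\end{equation}

Second, let $\theta\ge h^{1/3}$, and let $\mu$ give mass $\theta^{-2}$ to each of $O(\theta^3/h)$ points with mutual distances $\gtrsim h/\theta$. Then
$$|\mu|\lesssim\theta/h,\qquad T\mu^*(h/T)\lesssim\min\big(T\theta/h,\ \theta^{-2}(T+\theta)\big).$$
The resulting terms increase geometrically up to $T=h/\theta^2$, decrease up to $T=\theta$, and then increase up to $T=1$. Evaluating at $T=h/\theta^2$ and at $T=1$ gives
\begin{equation}\label{discrete}
\|T_\mu\|^2\lesssim h^{-2\sigma}\Big(\theta^{1/3}+(h/\theta^3)^{\frac{2(n-2)}{3n}}\Big).
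\end{equation}

\subsection{Decomposition by angle}
After applying a cutoff to $\phi$, we may assume that $u$ is microlocalized in a small neighbourhood of $m_0$. We must show that $\|u\|_{L^p}\lesssim h^{-\sigma}$.

Let $\rho=h^{\varepsilon_1}$, where $\varepsilon_1=\varepsilon_1(n)>0$ is small and is chosen in \S\ref{large}. Take a dyadic partition of unity in $I$, with three kinds of pieces:
\begin{itemize}
\item one piece supported in $I\le-\rho/2$;
\item one piece supported in $|I|\le\rho$;
\item pieces $\chi_\theta$ supported in $I\approx\theta^2$, for dyadic $\theta\gtrsim\rho^{1/2}$.
\end{itemize}
Inserting these between $\F_b$ and $\F_a^*$ gives
$$u=u_-+u_0+\sum_\theta u_\theta .$$
By Egorov's theorem, each term is obtained from $u$ by an operator with symbol in $S_\varepsilon$, supported where the corresponding piece is.

The term $u_-$ is microlocalized where $r_0\gtrsim\rho$. Let $e$ be a real symbol supported in such a region and equal to $1$ on the microsupport of $u_-$. Apply Lemma \ref{flux} with $q_0=0$ and $q_1=\chi(x/c\rho)e^2/r$. This $q$ vanishes near $\Z$ when $c$ is small. So $\|u_-\|\lesssim1$, and $\|u_-\|_{L^p}\lesssim h^{-\sigma}$ by \eqref{bern}.

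The same choice at scale $\theta^2$ has $|q|+|\{H,q\}|\lesssim\theta^{-4}$ on $\Z$. It gives the crude bound
\begin{equation}\label{crude}
\|\tilde\chi_\theta^wu\|\lesssim\theta^{-2}
\end{equation}
for any cutoff $\tilde\chi_\theta$ to $I\approx\theta^2$ near $m_0$. In particular $\|u_\theta\|\lesssim\theta^{-2}$.

\subsection{Small angles: the term $u_0$}
We first make $\phi$ smooth in $x$. Extend it evenly, let $\chi$ be $1$ on a large interval, and put $w=(1-\chi(hD_x))\phi$. The family $R(|x|)$ is Lipschitz in $x$, so its commutator with $\chi(hD_x)$ applied to $\phi$ is $O(h)$. The tangential frequencies of $\phi$ are bounded, so $\|(hD_x)^2w\|\le C\|w\|+O(h)$. It follows that $\|w\|_{H_h^2}\lesssim h$, and the trace of $w$ is $O(h^{1/2})$ in $L^2$. We may therefore replace $\phi$ by $\chi(hD_x)\phi$.

Let $\phi_1=\psi(x/\rho)\phi$. Here $\psi\in C_c^\infty$ is $1$ on so long an interval that $X\ge4\rho$ on the support of $\psi'(x/\rho)$, $x>0$. For an amplitude $c(x,z,\ups)$ define
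$$\V_cf(X,\ups)=h^{-\frac{n-1}2}\int e^{-i\vartheta(x,z,\ups)/h}\,c\,f(x,z)\,dz,\qquad X\ge0,\quad |I|\le\rho,$$
where $x=x(X,z,\ups)$ is obtained by inverting $x\mapsto X$.

Suppose that $f$ is supported in $0\le x\lesssim\rho$, and that $\|(hD_x)^jf\|\le C_jh^{-C}$ for all $j$. We claim that
\begin{equation}\label{Vbound}
\|\V_cf\|\lesssim\|f\|+O(h^\infty).
\end{equation}
To see this, extend $f$ to $x<0$ by a Seeley extension and take the semiclassical Fourier transform in $x$. Frequencies $|\xi|\ge c'/\rho$ are negligible, for any fixed $c'>0$. For the rest, put $X=\rho X'$ and $\xi=\xi'/\rho$. The phase $\xi x-\vartheta$ is then uniformly smooth in $(X',\ups;\xi',z)$. Its mixed Hessian is block triangular up to $O(c'+\rho)$, with invertible diagonal blocks $\p_Xx$ and $-\p_\ups\p_z\vartheta$. H\"ormander's $L^2$ theorem \cite{Ho2} gives \eqref{Vbound}.

Let $v=\V_a\phi_1$. Since $a$ is independent of $x$ and $\p_x\vartheta=0$ at $x=0$, we have
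$$v|_{X=0}=\F_a^*u,\qquad \p_Xv|_{X=0}=0 .$$
For any smooth $c$ and $w(X,\ups)$, the chain rule and \eqref{eik} give
\begin{equation}\label{chain}
P\big(e^{i\vartheta/h}c\,w\big)=e^{i\vartheta/h}\big(cE\,P_0w+(ce_0+hc_2)w+(ce_1+hc_3)hD_Xw\big),
\end{equation}
with smooth bounded $c_2,c_3$. Take $c=aX_x/E$ and $w$ compactly supported in $X>0$, and pair with $\phi_1$. We find that $P_0v$ is the sum of $\V_{a/E}P\phi_1$, of terms $h\V_{c'}\phi_1$ and $h\V_{c''}hD_x\phi_1$, and of terms involving $e_0,e_1$. The last are $O(h^{-n}\rho^{K-1})$, which is $O(h)$ when $K$ is large.

The commutator of $P$ with $\psi(x/\rho)$ contributes $O(h/\rho)$, and only for $X\ge4\rho$. So \eqref{Vbound} yields
\begin{equation}\label{model}
\|v\|\lesssim1,\qquad \|P_0v\|_{L^2(X\le3\rho)}\lesssim h,\qquad \|P_0v\|\lesssim h/\rho .
\end{equation}

The Neumann realization of $(hD_X)^2+X$ on the half-line has an orthonormal basis of eigenfunctions $\Psi_k$, proportional to $\mathrm{Ai}(h^{-2/3}(X-I_k))$. Here $-h^{-2/3}I_k$ are the zeros of $\mathrm{Ai}'$. The standard properties of the Airy function give
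$$h^{2/3}\le I_k\approx(hk)^{2/3},\qquad I_{k+1}-I_k\approx hI_k^{-1/2},\qquad |\Psi_k(0)|^2=I_k^{-1}.$$
Write $v=\sum_k\Psi_k(X)F_k(\ups)$, so that $(I_k-I)F_k=\langle P_0v,\Psi_k\rangle$.

Consider first the part of $v$ with $I_k>2\rho$. By \eqref{model}, it and its image under $(hD_X)^2+X$ are $O(h\rho^{-2})$. Its trace is thus $O(h^{1/2}\rho^{-2})=O(1)$ in $L^2$, and it contributes $O(h^{-\sigma})$ to $\|u_0\|_{L^p}$.

For $I_k\le2\rho$, the function $\Psi_k$ is negligible on $X\ge3\rho$. Bessel's inequality and \eqref{model} then give
\begin{equation}\label{weights}
\sum_{I_k\le2\rho}\int\Big(1+\frac{(I-I_k)^2}{h^2}\Big)|F_k|^2\,d\ups\lesssim1 .
\end{equation}
Absorb the cutoff to $|I|\le\rho$ into $F_k$, and put $f_k^\delta(\nu)=F_k(I_k+\delta,\nu)$. The remaining part of $u_0$ is $h^{-1/2}\int U_\delta\,d\delta$, where
$$U_\delta=h^{-d/2}\sum_{I_k\le2\rho}\Psi_k(0)\int e^{i\vartheta(z,I_k+\delta,\nu)/h}\,b\,f_k^\delta(\nu)\,d\nu .$$
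For dyadic $\theta\ge h^{1/3}$, apply \eqref{discrete} to the terms with $\theta^2\le I_k<4\theta^2$. The measure $\mu$ sits at the points $I_k+\delta$, and the function is $\theta^2\Psi_k(0)f^\delta_k$. Both terms in \eqref{discrete} sum geometrically in $\theta$, because $n\ge3$. Hence
$$\|U_\delta\|_{L^p}\lesssim h^{-\sigma}\Big(\sum_k\|f^\delta_k\|^2\Big)^{1/2}.$$
By Cauchy--Schwarz in $\delta$ and \eqref{weights}, the integral of the last factor is $O(h^{1/2})$. This proves $\|u_0\|_{L^p}\lesssim h^{-\sigma}$.

\subsection{Larger angles: the terms $u_\theta$}\label{large}
In the model, the billiard map sends $(S,Y,I,\nu)$ to $(S-2\sqrt I,Y,I,\nu)$. The next lemma bounds the flux through any set that its orbits meet boundedly often.

\begin{lemma}\label{orbit}
Fix $K_0$, and let $\varepsilon_1$ be small and $K$ large in terms of $K_0$. Let $\mathsf b\ge0$ be a symbol supported near $m_0$ where $I\approx\theta^2$, with $|\p^\alpha\mathsf b|\le C_\alpha\theta^{-K_0(1+|\alpha|)}$. Suppose that
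$$\sum_{j\in\mathbb Z}\mathsf b(S+2j\sqrt I,Y,I,\nu)\lesssim1 .$$
Then $\theta\,\langle\mathsf b^wu,u\rangle\lesssim1$.
\end{lemma}

\begin{proof}
The generating function $\vartheta+\Xi X$ defines canonical coordinates $(X,S,Y;\Xi,I,\nu)$ on the full phase space. At $x=0$ we have $X=0$ and $\xi=\Xi X_x$, and the other coordinates agree with the boundary ones. The quantities $S-\Xi$, $Y$, $I$ and $\nu$ Poisson commute with $\Xi^2+X-I$.

Let $\psi(z)$ be a fixed cutoff that is $1$ on the support of $\mathsf b$. On $\Z$ put
$$q=\psi(z)\sum_{j\ge0}\mathsf b\big(S-\Xi+(2j+1)\sqrt I,\,Y,I,\nu\big).$$
Then $|q|\lesssim1$. On the support of $q$, \eqref{eik} gives $X\lesssim\theta^2$ and $\Xi^2+X-I=O(\theta^{2K})$. So for large $K$ we have $|\{H,q\}|\lesssim1$ on $\Z$. At $x=0$ we have $\Xi=\pm\sqrt I+O(\theta^{2K-1})$, and the sum telescopes:
$$q|_{\xi=\sqrt{-r_0}}-q|_{\xi=-\sqrt{-r_0}}=\mathsf b+O(\theta^{4}).$$

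Since $\p_\tau r\ne0$, we can use $(x,z,\xi,\eta)$ as coordinates on $\Z$. By Whitney's theorem on even functions \cite{Wh}, we can write $q=f_0(\xi^2)+\xi f_1(\xi^2)$, with $C^j$ norms of $f_0,f_1$ controlled by $C^{2j+2}$ norms of $q$. Put $q_j=f_j(-r)$, with a fixed cutoff. These symbols lie in $S_\varepsilon$ when $\varepsilon_1$ is small. We may cut them off to $|I|\lesssim\theta^2$ without changing them on $\Z$, and we may take $q_1|_{x=0}$ to be supported in $I\approx\theta^2$. At $x=0$,
$$-r_0q_1=\tfrac12\sqrt{-r_0}\,\big(\mathsf b+O(\theta^4)\big),\qquad \sqrt{-r_0}\approx\theta .$$
The lemma now follows from Lemma \ref{flux}, the sharp G\aa rding inequality and \eqref{crude}.
\end{proof}

We now prove that
\begin{equation}\label{high}
\|u_\theta\|_{L^p}\lesssim h^{-\sigma}\theta^{1/6}.
\end{equation}
Summing over $\theta$ will then finish the proof of Proposition \ref{gliding}. We may assume that $\theta$ is small, by shrinking the neighbourhood of $m_0$.

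\smallskip
\noindent{\bf Step 1: the set of large values.} Fix $N_1$ with $N_1(p-2)\ge p+4$. Put
$$\Lambda=h^{-\frac{n-1}2}\theta^{N_1},\qquad \Omega=\{|u_\theta|>\Lambda\}.$$
By \eqref{crude},
$$\int_{\Omega^c}|u_\theta|^p\lesssim\Lambda^{p-2}\theta^{-4}\le(h^{-\sigma}\theta)^p .$$
Let $z_1,\dots,z_{n_0}$ be a maximal $h$-separated subset of $\Omega$. The frequencies of $u_\theta$ are $O(1/h)$, so $\sum_i|u_\theta(z_i)|^2\lesssim h^{1-n}\|u_\theta\|^2$. Therefore
$$n_0\lesssim\theta^{-2N_1-4}.$$
Sort the $z_i$ into the cubes $Q$ of a grid of side $\theta$, and keep only the occupied cubes. After splitting these into boundedly many families, we may assume that distinct cubes are at distance at least $\theta$. Let $\Omega_Q$ be the part of $\Omega$ within distance $h$ of the points $z_i\in Q$.

\smallskip
\noindent{\bf Step 2: assigning rays to cubes.} Let $\omega=\theta^{4N_1+11}$. Let $\chi$ be $1$ on the unit ball of $\R^d$, supported in the ball of radius $2$, with $0\le\chi\le1$. Define functions of $(Y,\ups)$ by
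$$a_Q=1-\prod_{z_i\in Q}\Big(1-\chi\Big(\frac{Y-\p_\nu\vartheta(z_i,\ups)}\omega\Big)\Big),$$
and define $\tilde a_Q$ in the same way with $2\omega$ in place of $\omega$. Thus $a_Q$ selects the rays that pass near a peak in $Q$.

Let $\psi_Q(z)$ be a bump function adapted to $Q$ and equal to $1$ near $Q$. Let $\tilde\chi_\theta$ be a cutoff to $I\approx\theta^2$ that is $1$ on the microsupport of $u_\theta$. Put
$$c_Q=\psi_Q\,\tilde\chi_\theta\,a_Q\prod_{Q'\ne Q}(1-\tilde a_{Q'}).$$
For each $(Y,\ups)$, at most one $c_Q$ is nonzero. On its support, $S$ ranges over an interval of length $O(\theta)$. So $\mathsf b=\sum_Qc_Q^2$ satisfies the hypotheses of Lemma \ref{orbit}, with $K_0$ depending only on $n$. This fixes $\varepsilon_1$, and then $K$.

Let $\op$ denote left quantization, and put $v_Q=\op(c_Q)u_\theta$. Lemma \ref{orbit} and the symbol calculus give
\begin{equation}\label{disjoint}
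\sum_Q\|v_Q\|^2\lesssim\theta^{-1}.
\end{equation}

\smallskip
\noindent{\bf Step 3: the shared rays are negligible.} Fix $z\in\Omega_Q$. On the fibre over $z$ we have $Y=\p_\nu\vartheta(z,\ups)$, so $\psi_Q=a_Q=1$ there. Hence $c_Q=\tilde\chi_\theta$ on this fibre, except where
$$|\p_\nu\vartheta(z,\ups)-\p_\nu\vartheta(z_j,\ups)|\le4\omega$$
for some $z_j$ with $|z-z_j|\gtrsim\theta$. By the alternative after \eqref{Theta}, for fixed $I$ and $j$ this confines $\nu$ to a set of measure $O((\omega/\theta)^d)$. Since $d\ge1$, the exceptional part of the fibre has measure $O(n_0\omega/\theta)=O(\theta^{2N_1+6})$. By Cauchy--Schwarz in $\zeta$,
$$|u_\theta(z)-v_Q(z)|\lesssim h^{-\frac{n-1}2}\theta^{N_1+3}\|u_\theta\|\lesssim\theta\Lambda .$$
Thus $|u_\theta|\le2|v_Q|$ on $\Omega_Q$.

Each $v_Q$ is microlocalized near $m_0$ where $|I|\lesssim\theta^2$. So \eqref{shell} and \eqref{disjoint} give
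$$\|u_\theta\|_{L^p(\Omega)}\lesssim\Big(\sum_Q\|v_Q\|_{L^p}^2\Big)^{1/2}\lesssim h^{-\sigma}\theta^{2/3}\theta^{-1/2}.$$
This proves \eqref{high} and Proposition \ref{gliding}.\qed

\subsection{Sharpness in Theorem \ref{T1}}
First let $p\le p_c$. Choose a glancing point over $\Gamma$ with $\p_xr>0$, and apply Lemma \ref{phases} there. Fix $\ups=(I_1,\eta_0)$, and put $Y_0(z)=\p_\nu\vartheta_0(z,\eta_0)-y_0$. With a cutoff $\psi$ near the base point, independent of $x$ near $x=0$, let
$$\phi=h^{-d/4}\,e^{i\vartheta/h}\,\Psi_1(X)\,\chi(h^{-1/2}Y_0)\,\psi(x,z).$$
This function satisfies the Neumann condition. It has norm $\approx1$ and is concentrated in $x\lesssim h^{2/3}$.

We have $VY_0=0$ and $X_z=O(x)$. So the terms of $P\phi$ with one derivative on $\chi$ are $O(h^{1/2}h^{2/3})$, and those with two are $O(h)$. Together with \eqref{chain}, this shows that $\|\phi\|_P\lesssim1$. On the other hand, $|u|\approx h^{-1/3-d/4}$ on a subset of $\Gamma$ of measure $\approx h^{d/2}$. Hence $\|u\|_{L^p(\Gamma)}\gtrsim h^{-\sigma_1(p)}$.

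Now decompose $\phi$ into spectral clusters. The part with frequency outside $[\lambda/2,2\lambda]$ is $O(h)$ in $H^2_h$, so its trace is negligible. The cluster at distance $j$ from $\lambda$ has norm $c_j$, with $\sum_j(1+j^2)c_j^2\lesssim1$. Thus $\sum_jc_j\lesssim1$, and $\|\Pi_\mu\|_{L^2\to L^p(\Gamma)}\gtrsim\mu^{\sigma_1(p)}$ for some $\mu\approx\lambda$.

For $p\ge p_c$ we use the usual focusing example. Fix $z\in\Gamma$. The Neumann heat kernel at $(z,z)$ is $\gtrsim t^{-n/2}$, so $\Pi_\lambda(z,z)\gtrsim\lambda^{n-1}$ along a sequence $\lambda\to\infty$. The $L^2$-normalization of $\Pi_\lambda(\cdot,z)$ has gradient $O(\lambda^{(n+1)/2})$, by \eqref{sup} and elliptic regularity. It is therefore $\gtrsim\lambda^{(n-1)/2}$ on a ball of radius $c/\lambda$ about $z$. This gives the exponent $(n-1)s$.\qed

\section{Rellich commutator estimates}\label{S4}

In this section a prime denotes $\p_x$. By density we may assume that $\phi$ is smooth.

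\subsection{Multipliers that vanish on the boundary}
Let $C(x)$ be a smooth family of self-adjoint tangential operators with $C(0)=0$. Integrating by parts in $x$, and using $\phi'(0)=0$, we obtain
\begin{equation}\label{rellich}
\begin{split}
2\Re\big\langle P\phi,\,C\phi'+\tfrac12C'\phi\big\rangle
={}&2\langle C'h\phi',h\phi'\rangle+h\,\Re\langle h\phi',C''\phi\rangle\\
&-\Re\langle CR'\phi,\phi\rangle+\Re\langle[C,R]\phi,\phi'\rangle .
\end{split}
\end{equation}
We use the profile $\beta(x)=1-e^{-x/l}$, for which $|\beta''|=\beta'/l$.

\begin{proof}[Proof of Lemma \ref{basic}(a)]
Take $C=\beta$ and $l=h^{2/3}$. The second term on the right of \eqref{rellich} is at least $-\int\beta'|h\phi'|^2-h^2l^{-3}\|\phi\|^2$. The last term vanishes, and the left side and the third term are $O(1)$. Hence $\int\beta'|h\phi'|^2\lesssim1$. It follows that
$$\|u\|^2\lesssim l^{-1}\|\phi\|^2+l\int_{x\le l}|\phi'|^2\lesssim l^{-1}+l^2h^{-2}\lesssim h^{-2/3}.\qedhere$$
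\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}(c)]
Choose $\chi(t)$ with $\p_t\chi\ge\mathbf 1_J$ and $|\chi|\le2|J|$. Since $A\phi$ satisfies the Neumann condition,
$$\big|\big\langle\tfrac ih[P,\chi]A\phi,A\phi\big\rangle\big|\le4|J|\,h^{-1}\|PA\phi\|\,\|A\phi\|\lesssim|J| .$$
The commutator has principal symbol $\p_t\chi\,\p_\tau r$. Now apply G\aa rding's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}(d)]
Replace $\phi$ by $A\phi$. All symbols below then matter only near $\operatorname{supp}a$. Let $W(r)$ be smooth, positive and nondecreasing, with $W(r)=(\delta^2-r)^{\epsilon-1/2}$ for $r\le0$. Then
$$W+2r\,\p_rW\ge2\epsilon W,\qquad -rW^2\le C,$$
with $C$ independent of $\delta$. Put
$$B=(W(r)^{1/2})^w,\qquad v=B\phi,\qquad C(x)=\beta B^2,\qquad l=\Lambda h^{2/3},$$
where $\Lambda$ is a large constant. We examine the terms of \eqref{rellich}. Errors of size $h/l$ and $h^2/l^2$ are $o(1)$.

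Integration by parts and the equation give $\|B^2h\phi'\|^2=\langle(-rW^2)^w\phi,\phi\rangle+o(1)$. So the left side of \eqref{rellich} is $O(1)$, uniformly in $\delta$. The last term is $o(1)$, since $\{W(r),r\}=0$. The first term equals
$$2\int\beta'|hv'|^2-2\Re\langle\beta(B^2)'R\phi,\phi\rangle+o(1).$$
Its second part combines with $-\Re\langle CR'\phi,\phi\rangle$ into an operator with principal symbol
$$-\beta\,\p_xr\,(W+2r\,\p_rW)\ge2c\epsilon\,\beta W .$$
Finally, the term with $C''$ is at least $-\int\beta'|hv'|^2-\Lambda^{-3}\int e^{-x/l}|v|^2-o(1)$. Altogether, for small $h$,
$$\Lambda^{-3}\int e^{-x/l}\big(|lv'|^2-|v|^2\big)+2c\epsilon\int\beta|v|^2\lesssim1 .$$
Poincar\'e's inequality on a short interval at $x=0$ gives an absolute constant $C_0$ with
$$2\int e^{-x/l}|v|^2\le\int e^{-x/l}|lv'|^2+C_0\int\beta|v|^2 .$$
Choose $\Lambda$ with $C_0\Lambda^{-3}\le c\epsilon$. Then $\|v\|^2\lesssim1$, uniformly in $\delta$. Since $W\gtrsim\delta^{2\epsilon-1}$ where $|r|\lesssim\delta^2$, the claim follows from G\aa rding's inequality.
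\end{proof}

\subsection{Multipliers that see the boundary}

\begin{proof}[Proof of Lemma \ref{flux}]
We first show that if $c=c_0+c_1\xi$, with $c_j\in S_\varepsilon$ real and $|c|\le1$ on $\Z$, then
\begin{equation}\label{size}
\|c_0^w\phi\|+\|c_1^whD_x\phi\|\lesssim1 .
\end{equation}
The hypothesis gives $|c_0|\le1$ on $\{r\le0\}$, and $-rc_1^2\le1$ everywhere. Integration by parts, the Neumann condition and the equation give
\begin{equation}\label{parts}
\|c_1^whD_x\phi\|^2=-\langle(rc_1^2)^w\phi,\phi\rangle+O(h^{3/4}).
\end{equation}
The right side is $O(1)$ from above, by the sharp G\aa rding inequality.

Next let $e$ be a cutoff at scale $h^{1/20}$ to the region $r\ge h^{1/20}$, equal to $1$ where $r\geq2h^{1/20}$ on a large compact set. The identity \eqref{parts} also holds for $c_1=e/\sqrt r$. Its left side is nonnegative, so $\|e^w\phi\|\lesssim h^{3/8}$. Since $\p_\zeta r\neq0$ on $\{r=0\}$ and $\varepsilon$ is small, we have $|c_0|\le2$ where $r\le2h^{1/20}$. Writing $c_0=c_0(1-e)+c_0e$ completes the proof of \eqref{size}.

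Now put $Q=q_0^w+\frac12(q_1^whD_x+hD_xq_1^w)$. Green's formula for $P$ and for $Q$ gives
$$\big\langle\tfrac ih[P,Q]\phi,\phi\big\rangle=-\tfrac2h\Im\langle Q\phi,P\phi\rangle+\langle q_1^wRu,u\rangle_{x=0}+O(h^{1-C\varepsilon})\|u\|^2 .$$
Here we used $\phi'(0)=0$ and $(hD_x)^2\phi=P\phi-R\phi$; the two boundary terms containing $P\phi$ cancel. The error is $O(1)$ by Lemma \ref{basic}(a). The first term on the right is $O(1)$ by \eqref{size}.

The bracket $\{H,q\}$ is a quadratic polynomial in $\xi$, so we can write it as $c_0+c_1\xi+c_2H$. Correspondingly,
$$\tfrac ih[P,Q]=c_0^w+c_1^whD_x+c_2^wP+O_{H_h^2\to L^2}(h^{1-C\varepsilon}).$$
On $\Z$ we have $|c_0+c_1\xi|\le1$. The proof of \eqref{size} applies to these symbols as well, so the left side is also $O(1)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{basic}(b)]
We may assume that $b$ is real. Apply Lemma \ref{flux} to a small constant multiple of $q=\xi\,\chi(x)b^2/r$, where $\chi(0)=1$ and $\chi$ is supported near $0$. This gives $\langle(b^2)^wu,u\rangle\lesssim1$. The difference between this and $\|b^wu\|^2$ is $O(h)\|u\|^2=O(1)$.
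\end{proof}

\end{document}
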